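# Singular symplectic varieties with a principally polarized Lagrangian fibration

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify, in every dimension, the possibly singular symplectic varieties with a principally polarized Lagrangian fibration over $\mathbf P^n$, under one condition on the fibres in codimension two. Up to terminalization and locally trivial deformation, they are exactly the moduli spaces of semistable sheaves on K3 surfaces, with Mukai vector of arbitrary divisibility. No assumption is made on Betti numbers.

## 1. Introduction

Rapagnetta [Ra] used singular moduli spaces of sheaves to deform O'Grady's manifolds to Lagrangian fibrations. He also found that two different deformation types can have the same Fujiki constant. This raises the question of how far the numerical data of a Lagrangian fibration determine the variety. We address it for principal polarizations, allowing singularities.

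A *symplectic variety* here is a complex projective variety $X$ of dimension $2n\ge4$ with symplectic singularities and symplectic form $\sigma$, such that $h^1(\mathcal O_X)=0$, $h^2(\mathcal O_X)=1$ and $\chi(\mathcal O_X)=n+1$. This includes all irreducible symplectic varieties, which are the symplectic factors in the singular Beauville–Bogomolov decomposition.

Let $k\ge1$ and $g\ge2$. Let $\mathsf M(k,g)$ be the moduli space of semistable sheaves on a K3 surface, for a generic polarization, with Mukai vector $kv$, where $v$ is primitive and $v^2=2g-2$. Its dimension is $2n$ with $n-1=k^2(g-1)$, and its locally trivial deformation class depends only on $(k,g)$ [PR]. There are three cases.

- For $k=1$ it is smooth, of $K3^{[n]}$ type.
- For $(k,g)=(2,2)$ it has O'Grady's symplectic resolution, of type OG10.
- Otherwise it is factorial and terminal, is singular in codimension $4(k-1)(g-1)-2\ge6$, and has no symplectic resolution [KLS].

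Write $\widetilde{\mathsf M}(k,g)$ for the resolution in the second case, and for $\mathsf M(k,g)$ otherwise.

**Theorem A.** *Let $X$ be a symplectic variety and $\pi:X\to\mathbf P^n$ a surjection with connected fibres. Suppose that a $\pi$-ample line bundle $M$ induces a principal polarization on the general fibre. Let $\widetilde X$ be a $\mathbf Q$-factorial terminalization of $X$, and assume:*

(R) *Outside a subset of codimension three in $\mathbf P^n$, every fibre of $\widetilde X$ that meets $\operatorname{Sing}\widetilde X$ has a reduced component.*

*Then $\widetilde X$ is locally trivially deformation equivalent to $\widetilde{\mathsf M}(k,g)$ for some $k,g$ with $k^2(g-1)=n-1$.*

Condition (R) holds if every fibre of $\pi$ has a reduced component. It also holds if $\widetilde X$ is smooth in codimension four, by (F3) below.

Every $(k,g)$ occurs. Take the Mukai vector $(0,kH,0)$ on a K3 surface with Picard group $\mathbf ZH$, with the support map and the theta line bundle. Thus there is one type for each square divisor of $n-1$. In particular, if $n-1$ is square-free, $X$ must have a symplectic resolution.

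**Corollary B.** *Let $X$ be a compact hyperkähler manifold of dimension $2n\ge4$ with classes $l,m\in H^2(X,\mathbf Z)$ such that $\int l^{2n}=0$ and $\int l^nm^n=n!$. Then $X$ is of type $K3^{[n]}$ or OG10. In particular, these types are determined by their Beauville lattice and Fujiki constant.*

**Previous results.** The classification results known to me concern manifolds.

- Markushevich and Sawon treated fibrations by Jacobians under additional hypotheses (see [Sw]).
- Debarre, Huybrechts, Macrì and Voisin [DHMV] proved Corollary B for $n=2$, settling a conjecture of O'Grady.
- Recent preprints treat fourfolds and sixfolds with $b_2=23$ [FWZ, Six], and the degree-one case in high dimension [HD].
- The report [JS] announces and outlines a classification of all hyperkähler manifolds with $b_2\ge5$, using the Radon transform.

**What is new.** Theorem A covers singular varieties, and it characterizes infinitely many deformation types that contain no manifold. It also includes the case $b_2=4$. I claim no priority for manifolds with $b_2\ge5$. I have not removed (R), and I do not treat non-principal polarizations.

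The proof of Theorem A uses none of the 2026 preprints. Corollary B uses the recent SYZ and projective-base theorems.

**Method.** We show that the Mordell–Weil lattice over a general line is rationally spanned by an irreducible root system. The rational curves on the theta divisor give a weight of norm $(n-1)/2$. An inequality for polar varieties then leaves two cases, which produce a K3 surface and a cubic fourfold. The link between Weyl groups, abelian varieties and Gauss maps is inspired by work of Kanev, Donagi and Krämer.

## 2. Reduction to Picard rank two

Put $B=\mathbf P^n$, $L=\pi^*\mathcal O(1)$, $l=c_1(L)$ and $\theta=c_1(M)$. Write $X_Z=\pi^{-1}(Z)$. We use the following facts.

**(F1)** [BL] Locally trivial deformations are unobstructed and satisfy local Torelli for the Beauville form $q$. Small ones preserve $\mathbf Q$-factoriality, and a deformation with a line bundle of positive square is projective. For line bundles $D$, the number $\chi(D)$ is a polynomial in $q(D)$. Birational $\mathbf Q$-factorial terminal symplectic varieties are locally trivially deformation equivalent, and the birational map preserves $q$.

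**(F2)** [Sc] The map $\pi$ is equidimensional with Lagrangian fibres, hence flat. Its general fibre is an abelian variety contained in $X_{\rm reg}$.

**(F3)** [Ka, Na] The singular locus is a finite union of symplectic leaves, of codimension at least $4$ if $X$ is terminal. Functions pulled back from $B$ Poisson commute, so $\pi$ has rank at most $j$ on a leaf of dimension $2j$.

**(F4)** [LMP] Let $X$ be $\mathbf Q$-factorial and terminal. Distinct prime divisors pair non-negatively under $q$. If $E$ is prime and $q(E)<0$, a general point of $E$ lies on a curve $C\subset E\cap X_{\rm reg}$ with $E\cdot C=-2$ and class proportional to $q(E,\cdot)$. This curve is smooth rational, or a union of two homologous smooth rational curves.

**Lemma 2.1.** *In proving Theorem A we may assume the following. The variety $X$ is $\mathbf Q$-factorial and terminal of Picard rank two, $M=\mathcal O(\Theta)$ for a prime divisor $\Theta$, and the pullback of every prime divisor of $B$ is prime. Moreover, after scaling $q$,*
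$$q(l)=0,\qquad q(l,\theta)=1,\qquad q(\theta)=-2,\qquad \chi(D)=\binom{q(D)/2+n+1}{n}.\tag{1}$$

*Proof.* Replace $X$ by $\widetilde X$, so that $M$ is relatively nef and big. We obtain (1) by the argument of Ríos Ortiz and [DHMV, Theorem 3.1].

By vanishing and flatness, $R\pi_*M$ is a line bundle. Twist $M$ so that it is $\mathcal O_B$, and scale $q$ so that $q(l,\theta)=1$. Then $\chi(D)=\binom{q(D)/2+c+n}{n}$ with $c=-q(\theta)/2$. The equation $\chi(\mathcal O)=n+1$ gives $c=1$ or $c=-n-2$. The coefficient of $q^{n-1}$ is non-negative by Miyaoka's theorem on $c_2$, so $c=1$. Let $\Theta$ be the unique divisor in $|M|$.

If the fibre over a general point of a divisor of $B$ is $jF$, then $1=j\chi(M|_F)$, so $j=1$. By Zariski's lemma, an effective Weil divisor with class proportional to $l$ is therefore a pullback.

Let $X_t$ be a very general small locally trivial deformation of $(X,L,M)$. It has Picard rank two. The sections of $M$ and $M\otimes L$ deform, because their higher cohomology vanishes.

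Since $q(\theta)<0$, the divisor $\Theta_t$ has a prime component $E$ with $q(E)<0$. Its class is $a\theta+bl$ with $a\ne0$. Specialize $E$ to a divisor $E_0\le\Theta$. The class $\theta$ is primitive on the general fibre, so $a=1$. Then $\Theta-E_0$ is a pullback, and it is zero because $\pi_*M=\mathcal O_B$. So $\Theta_t$ is prime.

As $q(\theta+l,\theta)<0$, every member of $|M\otimes L|$ on $X_t$ contains $\Theta_t$. Hence $h^0(X_t,L)\ge n+1=h^0(X,L)$. So the sections of $L$ deform, and $\pi$ deforms with them. Condition (R) persists by semicontinuity. On $X_t$ every vertical prime divisor has class proportional to $l$, so it is a pullback. ∎

We keep these assumptions from now on. Let $A_b$ be the translation group of a smooth fibre $X_b$. Let $\iota$ be the fibrewise inversion that preserves $\Theta$.

**Lemma 2.2.** *The family $A\to B$ has no nonzero rational section.*

*Proof.* Translation by such a section preserves $q$, $l$, and $\theta$ modulo $l$. It therefore preserves $\theta$. It sends $\Theta$ to a different prime divisor $\Theta'$ with $q(\Theta,\Theta')=-2$, contrary to (F4). ∎

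## 3. Singular fibres

### 3.1. A group action and a degree formula

The following construction is familiar in the smooth case from work of Hwang–Oguiso and Arinkin–Fedorov.

Contracting Hamiltonian vector fields with $c_1(M)$ gives maps $\Omega^i_B\to R^i\pi_*\mathcal O_X$ which are generically bijective. For $i=n$ this is a nonzero endomorphism of $\omega_B$, hence an isomorphism. The top direct image commutes with base change. So $\bigwedge^\bullet T_p^*B\to H^\bullet(X_p,\mathcal O)$ is injective for every $p\in B$. This has two consequences.

First, let $\ell$ be a general line. Then $X_\ell$ is smooth, and Kollár's torsion-freeness theorem gives $R^i\pi_*\mathcal O_{X_\ell}=\Omega_B^i|_\ell$. Thus
$$h^{1,0}(X_\ell)=0,\qquad h^{2,0}(X_\ell)=1.\tag{2}$$

Second, the Hamiltonian flow $T^*B\to\operatorname{Aut}(X/B)$ has discrete fibres. It lands in the closure of $A$, which also has dimension $2n$, so its lift to the normalization of that closure is open. Hence the image of $T_p^*B$ is a connected commutative *algebraic* group $G\subset\operatorname{Aut}(X_p)$, with Lie algebra $T_p^*B$. Let $U$ be its maximal connected affine subgroup, and put $A'=G/U$.

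The stabilizers have the following properties.

- They are affine, as for any faithful action on a connected projective scheme.
- For $x\in X_{\rm reg}$, the space $\operatorname{Lie}G_x$ is the annihilator of $\operatorname{im}d\pi_x$. We call its dimension the *corank* of $x$.
- If $\pi$ is smooth at $x$, then $G_x$ is trivial. Indeed, an element of $G_x$ extends to a flow fixing a local section through $x$, and this flow is the identity on the nearby smooth fibres.

Now let $p$ be general in a subvariety $\Sigma$ of codimension $1$ or $2$. Generic smoothness gives $\operatorname{im}d\pi_x\supset T_p\Sigma$ for all $x\in X_p$, where at singular points $d\pi$ is taken along the leaf. Hence $\dim U\le\operatorname{codim}\Sigma$. By (F3), the set $X_p\cap\operatorname{Sing}X$ is empty in the first case and has dimension at most $n-2$ in the second.

Closed orbits are finite quotients of $A'$. Pulling back $\theta$ from one of them gives a polarization $\theta'$ on $A'$. It does not depend on the orbit, since all orbit maps are homotopic. Put $a=\dim A'$ and $d=\chi(\theta')$.

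**Lemma 3.1.** *Let $Y\subset X_p$ be an irreducible $G$-stable subvariety of dimension $a+k$. Its normalization is $G\times^H\Phi$, where $\Phi$ is a normal projective variety of dimension $k$, $H\supset U$, and $\Xi=H/U$ lies in $\ker\theta'$, a group of order $d^2$. Moreover*
$$\theta^{a+k}\cdot Y=\frac{(a+k)!}{k!}\cdot\frac{d\,\deg\Phi}{|\Xi|},\qquad\text{where }\deg\Phi=\theta^k\cdot\Phi.\tag{3}$$
*If $Y$ has a free open orbit, then $\Xi=0$.*

*Proof.* Let $\hat Y$ be the normalization. Dualize the homomorphism $A'\to\operatorname{Pic}^0\hat Y$ given by $g\mapsto g^*M\otimes M^{-1}$, and compose with the Albanese map. This gives a morphism $\hat Y\to A'^\vee$, equivariant for the isogeny $\theta':A'\to A'^\vee$. Take $\Phi$ to be a connected component of a fibre, and $H$ its stabilizer.

Split $G\to A'$ as a map of real Lie groups. Then $A'\times\Phi\to\hat Y$ is a covering of degree $|\Xi|$. The pullback of $\theta$ has no mixed Künneth component, because $\Phi$ maps to a point of $A'^\vee$. So it equals $\theta'+\theta|_\Phi$, which gives (3).

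If $G$ is open in $Y$, then $H$ is open in $\Phi$, and so $H$ is connected. ∎

### 3.2. Codimension one

Let $\Delta\subset B$ be the discriminant divisor.

**Lemma 3.2.** *For general $p$ in a component of $\Delta$, the fibre $X_p$ is integral. It has a transversal node or cusp along an abelian variety $Z_p$ with $\theta^{n-1}\cdot Z_p=(n-1)!$, and is smooth elsewhere.*

*For a node, the local monodromy $T$ on $H_1(X_b,\mathbf Z)$ is a primitive transvection. For a cusp, $T$ has order six on a unimodular sublattice of rank two and is trivial on its complement.*

*Proof.* The fibre is reduced by Lemma 2.1, and $\dim U=1$. By (3), each component has degree $n!\,d\deg\Phi$. The total degree is $n!$. So $X_p$ is irreducible, $d=1$, and $\Phi=\mathbf P^1$ has degree one. In particular, closed orbits are isomorphic to $A'$.

The dualizing sheaf is generated by the invariant volume form of $G$. So the conductor on $\Phi$ is $0+\infty$ if $U=\mathbf G_m$, and $2\infty$ if $U=\mathbf G_a$. This gives a node or a cusp.

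Over a transversal disc, the smooth locus is the Néron model, and its special fibre $G$ is connected. For $U=\mathbf G_m$ this means that $T$ is a primitive transvection. For $U=\mathbf G_a$, the invariant lattice is $H_1(A')$, which is unimodular. On its rank two complement $\det(1-T)=1$, so $T$ has order six. ∎

**Lemma 3.3.** *The local system $V=H_1(X_b,\mathbf R)$ is irreducible. The monodromy invariants in $H^*(X_b,\mathbf R)$ are spanned by the powers of $\theta$. The general fibre is indecomposable as a polarized abelian variety.*

*Proof.* By the invariant cycle theorem, $V$ has no invariants. The invariants in $H^2(X_b)$ come from divisors, since $X_b$ is Lagrangian. They are therefore spanned by $\theta$.

The monodromy group is generated by the conjugates of the operators $T$, so the subspaces $P_T=\operatorname{im}(T-1)$ span $V$. They cannot be split into two mutually orthogonal families, as that would give two invariant classes in $H^2$. An invariant subspace contains each $P_T$ to which it is not orthogonal. Hence $V$ is irreducible.

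An element of $\bigwedge^\bullet V$ fixed by $T$ is fixed by all transvections along vectors of $P_T$. These vectors span $V$ and are connected by non-orthogonality, so their transvections generate $\operatorname{Sp}(V)$. This gives the second claim.

The eigenvalues of $T$ other than $1$ are simple, and there are at most two of them. So $T$ cannot permute polar factors nontrivially, and irreducibility gives the last claim. ∎

### 3.3. Codimension two

**Proposition 3.4.** *Let $p$ be general in a subvariety of codimension two, and let $\ell_0$ be a general line through $p$. Then $\dim\operatorname{Sing}X_{\ell_0}\le n-2$.*

*Proof.* The variety $X_{\ell_0}$ is smooth away from $X_p$. It is singular at $x\in X_p\cap X_{\rm reg}$ exactly when a nonzero element of $\operatorname{Lie}G_x$ annihilates the direction of $\ell_0$. So we may assume that $\dim U=2$.

On the corank one locus, the stabilizer defines a $G$-invariant map $\gamma$ to $\mathbf P(\operatorname{Lie}U)=\mathbf P^1$. It suffices to show that $\gamma$ has finite image and that the fixed locus of $U$ has dimension at most $n-2$.

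**Step 1: $\gamma$ has finite image.** Suppose not. The fibres of $\gamma$ contain orbits of dimension $n-1$, so $\gamma$ is nonconstant on a component $F$ of $X_p$. This component is non-reduced, so $\theta^n\cdot F\le n!/2$. The group $U$ has a continuous family of subgroups, so $U=\mathbf G_a^2$.

In this step we replace $G$ by its faithful quotient on $F$. The kernel is finite, and Lemma 3.1 applies to the quotient with the same proof.

A general fibre of $\gamma$ on $\Phi$ consists of $e$ closures of $U$-orbits, each of some degree $c\ge1$. We have $H=U\times\Xi$. An element of $\Xi$ that preserves a general orbit acts on it as a translation of finite order, hence trivially. So $e\ge|\Xi|$.

Choose a basis $v_1,v_2$ of $\operatorname{Lie}U$, so that $v_2=\gamma v_1$ on $\Phi$. Linearize a very ample power $M^j|_\Phi$ and take a general section $f$. On a general orbit, $f$ is a polynomial of degree $jc$. For general $t$, the nonzero section
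$$(v_2-tv_1)^{jc}f=(\gamma-t)^{jc}\,v_1^{jc}f$$
vanishes to order $jc$ along $\gamma^{-1}(t)$. Hence $\deg\Phi\ge c^2e$.

Formula (3) now forces $d=1$, $\Xi=0$, $\deg\Phi=c=e=1$, and $[X_p]=2[F]$.

The normalized graph of $\gamma|_\Phi$ is fibred in rational curves of degree one, so it is a Hirzebruch surface. Since $\theta$ is nef on it with square one, $\Phi=\mathbf P^2$. The $U$-orbits are a single point $o$ and the punctured lines through $o$.

Let $F^\circ\subset F$ be the complement of the closed orbit. It lies in $X_{\rm reg}$ and has corank one everywhere. The normalization map is an immersion over $F^\circ$, because orbits are immersed and $\gamma=v_2(z)/v_1(z)$ for a local function $z$ on $X$.

It is also injective there. Two points with the same image have the same $\gamma$, so they differ by some $g\in G$. This element fixes an orbit closure in $F$ pointwise, including the closed orbit $A'$. Thus $g\in U$, and stabilizers in $U$ are connected.

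So along $F^\circ$ the scheme $X_p$ is locally twice a smooth divisor in a smooth $(n+1)$-fold. Let $I$ be its nilradical. Since $\omega_{X_p}$ is trivial, $I\cong\omega_{F^\circ}$. Since $F^\circ$ is Lagrangian, we also have
$$I=N^*_{F^\circ/X}/\operatorname{im}(\pi^*\Omega_B)\cong T_{F^\circ}/(\text{orbit directions})=\gamma^*T_{\mathbf P^1}.$$
On a line of $\Phi$ missing $o$, these two descriptions give degrees $-3$ and $2$. This is a contradiction.

**Step 2: $X_p$ is reduced.** We first show that $X_p$ has a smooth point. If it meets $\operatorname{Sing}X$, this is (R). Otherwise, we use the sections over general lines found in §4.1, whose construction does not use this proposition. They specialize to a section over $\ell_0$. It meets $X_p$ at a point where $\operatorname{im}d\pi$ contains the direction of $\ell_0$. By Step 1, this point has corank zero.

A component containing a smooth point has $\Xi=0$. So (3) leaves two cases:

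- $d=1$, and there is one component with $\deg\Phi=2$ or there are two with $\deg\Phi=1$;
- $d=2$, and there is one component, with $\deg\Phi=1$.

In both cases $X_p$ is reduced.

**Step 3: $U$ fixes no divisor $Z\subset X_p$ pointwise.** Suppose that it does. At a general point of $Z$, the transversal curve singularity is a complete intersection of embedding dimension three. It is Gorenstein of multiplicity at least four, so its $\delta$-invariant is at least four.

The conductor $\mathfrak c$ on the normalization of $X_p$ is anticanonical, and its pushforward contains $2\delta Z$. Each $\Phi$ is rational, and vanishing for $K+M$ on a resolution gives $-K_\Phi\cdot\theta\le\deg\Phi+2$. Therefore
$$2\delta\;\theta^{n-1}\cdot Z\ \le\ \theta^{n-1}\cdot\mathfrak c\ =\ (n-1)!\,d\sum_\Phi(-K_\Phi\cdot\theta)\ \le\ 6\,(n-1)!.$$

Apply (3) to $Z$. We find that $d=2$ and $\hat Z=(A'\times\Gamma)/\ker\theta'$, where $\Gamma$ is a curve of degree one. The inequality then gives $-K_\Phi\cdot\theta\ge2$. By parity it equals $3$, so $h^0(\Phi,M)\ge3$ and $\Phi=\mathbf P^2$.

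The group $U$ has an open orbit and a fixed curve in $\mathbf P^2$. So it is the translation group, $\Gamma$ is the line at infinity, and $\mathfrak c|_\Phi=3\Gamma$. The transversal curve thus has four branches and $\delta=6$.

The group $\ker\theta'$ acts faithfully on $\Gamma$. Indeed $\theta'\boxtimes\mathcal O(1)$ descends to $\hat Z$, while the commutator pairing of $\theta'$ is nondegenerate. So the four branches correspond to four distinct points $y_j\in\Gamma$.

Choose coordinates $(y,r)$ near $\Gamma=\{r=0\}$ with $v_1=r\partial_y$ and $v_2=-r(y\partial_y+r\partial_r)$. For a general local function $z$ on $X$, on the $j$-th branch we have
$$(v_1z,\,v_2z)=c_j\,r\,(1,-y_j)+O(r^2),\qquad c_j\neq0.$$
This maps the transversal curve birationally onto an ordinary planar quadruple point, which also has $\delta=6$. The map is therefore an isomorphism. This contradicts embedding dimension three. ∎

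## 4. The Mordell–Weil lattice of a line

### 4.1. Rulings

By (F4) and (1), a general point of $\Theta$ lies on a smooth rational curve $s$ with $\Theta\cdot s=-2$ and $l\cdot s=1$. (Two homologous components would each have $l$-degree $\frac12$.) We call these curves *rulings*. They are sections over lines.

A holomorphic two-form on a $\mathbf P^1$-bundle comes from the base. So rulings are tangent to the kernel of $\sigma|_\Theta$. Consequently the direction of the line $\pi(s)$ at $b$ is the image of $s(b)$ under the Gauss map $\Theta_b\dashrightarrow\mathbf P(T_bB)$.

This map is dominant by Lemma 3.3. Over a general line, the rulings therefore form one monodromy orbit, which is stable under $\iota$. Their number is the degree of the Gauss map, which is at most $n!$.

### 4.2. Heights

Let $\mathrm{Gr}$ be the Grassmannian of lines in $B$. For general $\ell$, put
$$H_\ell=\ker\big(H^2(X_\ell,\mathbf R)\to H^2(X_b,\mathbf R)\big)\big/\mathbf R[X_b],\qquad (x,y)=-\frac{x\,y\,\theta^{n-1}}{(n-1)!}.$$
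The fibres are irreducible, so $H_\ell=H^1(\ell,j_*V)$, where $j$ is the inclusion of the regular values. The form is positive definite on classes of type $(1,1)$.

Let $\mathrm{MW}$ be the group of rational sections of $A$ over $\ell$. The map $u\mapsto t_u^*\Theta-\Theta$ identifies it with the integral Hodge classes. By (2), $H_\ell^{2,0}$ is spanned by the monodromy-invariant class $\sigma$. So the orthogonal complement $\mathbb M$ of the invariants has type $(1,1)$, and its monodromy group $W$ is finite.

A torsion section extends to a rational section over $B$, by the Lefschetz theorem for $\pi_1$. So does an invariant section: its value at $b$ defines a rational map from the $\mathbf P^{n-1}$ of lines through $b$ to $A_b$, and this map is constant. By Lemma 2.2, $\mathrm{MW}$ is therefore a lattice in $\mathbb M$. Put $\mu=\dim\mathbb M$.

A section $s$ of $X_\ell$ is determined by its *position* $[s]=\frac12(s-\iota s)\in\mathbb M$.

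**Proposition 4.1.** *Every section over a general line satisfies*
$$\Theta\cdot s=\tfrac12\,\big|[s]\big|^2-\tfrac14(n+7).\tag{4}$$

*Proof.* Let $\nu_1$ and $\nu_2$ be the numbers of nodal and cuspidal fibres over $\ell$. We count them as in Sawon's discriminant formula. On $X_\ell$ there is an exact sequence
$$0\to\pi^*\Omega_B\to T_X\to\pi^*T_B\to\mathcal Q\to0,$$
where $\mathcal Q$ has length $1$ or $2$ along each $Z_p$. Hence $c_2(X)\,l^{n-1}\theta^{n-1}=(n-1)!\,(\nu_1+2\nu_2)$. The coefficient of $q^{n-1}$ in (1) then gives
$$\nu_1+2\nu_2=6n+18.$$

Over the regular values, give $M$ the standard metric in which Riemann's theta function has squared norm $(\det Y)^{1/2}e^{-2\pi\,{}^tyY^{-1}y}|\vartheta(z,\tau)|^2$. Here $y=\operatorname{Im}z$ and $Y=\operatorname{Im}\tau$. The curvature is $\omega+\frac12\kappa$, where $\omega$ is the flat (Betti) form representing $\theta$, and $\kappa$ is the $L^2$ curvature of $\pi_*\omega_{X/B}=\mathcal O(n+1)$.

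For $u\in\mathrm{MW}$ we have $|u|^2=2\int u^*\omega$, since both sides compute the Néron–Tate height. Hence $\int s^*\omega=\frac12|[s]|^2$.

It remains to find the singularities of the metrics. Let $t$ be a local coordinate on $\ell$ at a singular fibre. Use $s$ as the origin of the Néron model, and ignore factors of logarithmic growth.

*At a node*, $\tau_{11}-\frac{\log t}{2\pi i}$ and the other periods are holomorphic. Invariance of $\Theta$ under monodromy forces the characteristic $\frac12$ in the first variable. The theta series then has leading power $t^{1/8}$. So a generator of $M$ has norm of order $|t|^{1/8}$.

*At a cusp*, a generator of $\pi_*\omega_{X/B}$ has norm of order $|t|^{-1/6}$, because the local equation is $t=u^2+v^3$. After the base change $t=\epsilon^6$ there is good reduction, with fibre $E\times A'$ by Lemma 3.2. The growth of the norm shows that the coordinate $z_1$ on $E$ and the Néron coordinate $w$ satisfy $z_1=\epsilon w$. The limiting theta divisor is $\mu_6$-invariant, so it contains $\{0\}\times A'$, with multiplicity one. So a generator of $M$ has norm of order $|\epsilon|=|t|^{1/6}$.

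Therefore
$$\Theta\cdot s=\tfrac12|[s]|^2+\tfrac12\Big(n+1-\frac{\nu_2}6\Big)-\frac{\nu_1}8-\frac{\nu_2}6,$$
which is (4). ∎

Fix a ruling $s$ and put $\lambda=[s]$. Then
$$|\lambda|^2=\frac{n-1}2,\qquad \Theta\cdot(s+u)=-2+(\lambda,u)+\tfrac12|u|^2\quad(u\in\mathrm{MW}).\tag{5}$$
In particular $\mathbb M\ne0$, the lattice $\mathrm{MW}$ is integral, and $\lambda$ pairs integrally with its vectors of norm $2$.

### 4.3. The root system

Take a general plane $\Pi$, a general point $b\in\Pi$, and the pencil $P$ of lines in $\Pi$ through $b$.

The monodromy over $P$ is all of $W$. To see this, pull the universal line back to the Galois $W$-cover of $\mathrm{Gr}$. Let $B'\to B$ be the Stein factorization of its map to $B$. A general line lifts to $B'$, so $B'=B$ by Bertini. The cover is thus irreducible over the lines through $b$, and Bertini applies once more.

**Proposition 4.2.** *The representation $\mathbb M$ of $W$ is irreducible. It is spanned by an irreducible simply laced root system $R\subset\mathrm{MW}$ with roots of norm $2$. Each nontrivial local monodromy over $P$ is a reflection in a root or a Coxeter element of a subsystem $A_2$. The group $W$ is transitive on the roots up to sign, and on each Weyl orbit of minuscule weights.*

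*Proof.* The Radon transform takes a simple perverse sheaf on $\Pi$ to an object that is simple modulo constant sheaves [Br]. Applied to $IC(V)$, whose transform has general stalk $H_\ell$, this gives irreducibility.

There are two kinds of special lines $\ell_0$ in $P$.

*The line passes through one of the finitely many points of $\Pi$ where $\Delta$ is singular or Lemma 3.2 fails.* By Proposition 3.4, a general complete intersection surface in $X_{\ell_0}$ is smooth. It deforms to nearby $X_\ell$, and $H^2(X_\ell)$ injects into its cohomology. So the monodromy is trivial.

*The line is simply tangent to $\Delta$ at a general point $p$.* Transversally to $Z_p$, the degeneration is $t^2-\varepsilon=uv$ or $t^2-\varepsilon=u^2+v^3$. It is of type $A_1$ or $A_2$. The group $\pi_1(Z_p)$ acts trivially on the Milnor lattice, because this lattice is the suspension of the vanishing homology of the node or cusp, which injects into $H_1(X_b)$.

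Each vanishing sphere therefore sweeps out an integral class in $H_\ell$. Since $\theta^{n-1}\cdot Z_p=(n-1)!$, these classes form a root system $R_0$ of type $A_1$ or $A_2$, with roots of norm $2$. By the Picard–Lefschetz formula, the monodromy $g$ is a Coxeter element of $R_0$. In particular $R_0\subset\mathbb M$.

Let $R$ be the union of all conjugates of the systems $R_0$. If a vector $w$ pairs with $R_0$ in $\{0,\pm1\}$, its orbit under the Weyl group of $R_0$ equals its orbit under $g$. This applies to roots outside $R_0$ and to minuscule weights. Also $g$ is transitive on $R_0$ up to sign. Hence $R$ is a root system with the stated transitivity properties. It spans $\mathbb M$ and is irreducible because $\mathbb M$ is irreducible. ∎

## 5. An inequality for polar varieties

### 5.1. Quadratic forms

As $\ell$ varies, a section $s$ defines a map from a $\mathbf P^1$-bundle to $X$. The pullback of $\sigma$ descends to a closed two-form $\sigma_s$, defined locally on $\mathrm{Gr}$.

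Write $T_\ell\mathrm{Gr}=\operatorname{Hom}(\hat\ell,N)$, where $N=\mathbf C^{n+1}/\hat\ell$. Since the fibres are Lagrangian, $\sigma_s$ vanishes on the lines through any given point of $\ell$. Therefore $\sigma_s=Q\otimes\det$ for some $Q\in\operatorname{Sym}^2N^*$.

Locally on $B$, choose an origin fixed by $\iota$. It is Lagrangian, because $\iota^*\sigma=-\sigma$. It identifies $X$ symplectically with $T^*B$ modulo a lattice of closed one-forms. It follows that $\sigma_s$ depends linearly on $[s]$. We obtain linear maps $w\mapsto\sigma_w$ and $w\mapsto Q_w$ on $\mathbb M$. Let $r(w)$ be the generic rank of $Q_w$. The function $r$ is $W$-invariant and subadditive.

For $u\in\mathrm{MW}$, let $\varphi_u(\ell)=u(b)\in A_b$, as $\ell$ runs through the lines containing $b$. Evaluate $\sigma_u$ on one direction fixing $b$ and one moving $b$. This shows that the differential of $\varphi_u$ is
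$$Q_u:N\to N^*\subset T_b^*B.$$
The same holds for sections of $X$. The rulings sweep out $\Theta$, so $r(\lambda)=n-1$. Conversely,
$$\Theta\cdot s'<0\ \text{ and }\ \Theta\cdot s'\ne-2\quad\Longrightarrow\quad\det Q_{[s']}=0.\tag{6}$$
Otherwise the deformations of $s'$ would sweep out $\Theta$. They are tangent to $\ker\sigma|_\Theta$, so they would be rulings.

### 5.2. Degrees

Let $\widetilde P\to P$ be the Galois cover with group $W$.

**Lemma 5.1.** *The map $\varphi_u:\widetilde P\to A_b$ satisfies $\deg\varphi_u^*\theta=n\,|W|\,|u|^2/\mu$.*

*Proof.* On no line of $P$ does $V$ have invariants. For a tangent line, this holds because $T$ and $T^2$ have the same invariants. For the other special lines, the smooth surface section used in Proposition 4.2 has $b_1=0$ by (2), and hence so does a resolution of $X_{\ell_0}$.

The decomposition theorem for $\widetilde\Pi=\operatorname{Bl}_b\Pi\to P$ therefore gives
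$$IH^2(\widetilde\Pi,V)=H^1(P,j_*\mathbb M)=\big(H^1(\widetilde P)\otimes\mathbb M\big)^W,$$
compatibly with the pairings up to sign.

Let $E\subset\widetilde\Pi$ be the exceptional curve, and let $\rho:IH^2(\widetilde\Pi,V)\to H^2(E)\otimes V_b=V_b$ be restriction. After base change to $\widetilde P$, the class of the section $u$ restricts on $E$ to the class $[\varphi_u]\in H^1(\widetilde P)\otimes V_b$. Thus $\rho$ is induced by
$$\eta\otimes u\ \longmapsto\ |W|^{-1}\int_{\widetilde P}\eta\wedge[\varphi_u].$$

Its adjoint $\rho^*$ is the Gysin map. Since $E^2=-1$, we have $\rho\rho^*=\pm\mathrm{id}$. For an orthonormal basis $u_i$ of $\mathbb M$, this says that
$$\sum_i\varphi_{u_i*}\varphi_{u_i}^*=|W|\cdot\mathrm{id},$$
the sign being fixed by positivity. Taking traces gives $\sum_i\deg\varphi_{u_i}^*\theta=n|W|$.

Finally, $u\mapsto\deg\varphi_u^*\theta$ is a $W$-invariant quadratic form. By irreducibility it is a multiple of $|u|^2$. ∎

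**Proposition 5.2.** *Let $w$ be a root. Alternatively, let $w$ be the weight $e_1$ of $A_\mu$ with $\mu\ge3$, the weight $e_1$ of $D_\mu$ with $\mu\ge4$, or a minuscule weight of $E_6$ or $E_7$. Put $m=|Ww|$, and let $Y_w\to\mathbf P^{n-1}$ be the corresponding cover of degree $m$ of the lines through $b$.*

*There is a rational map $\psi:Y_w\dashrightarrow A_b$ with differential $Q_w$. The preimage of $P$ has $\psi^*\theta$-degree $nm|w|^2/\mu$. Moreover*
$$\prod_{i=0}^{j-1}\Big(1-\frac in\Big)\ \le\ m\Big(\frac{|w|^2}{\mu}\Big)^{j}\qquad\text{for }j\le r(w).\tag{7}$$

*Proof.* For a root, take $\psi=\varphi_w$.

Otherwise choose $k>0$ with $kw\in\mathbf ZR$. Consider the local solutions $(\psi_{w'})_{w'\in Ww}$ of
$$k\psi_{w'}=\varphi_{kw'},\qquad \psi_{w'}-\psi_{w''}=\varphi_{w'-w''}.$$
They form an $A_b[k]$-torsor over an open subset of $\mathbf P^{n-1}$.

In each listed case, every subsystem $A_1$ or $A_2$ is orthogonal to some $w'\in Ww$. So near the general point of any divisor, some $\varphi_{kw'}$ is single-valued. It is then regular, and it can be divided locally by $k$. The torsor is therefore unramified in codimension one, hence trivial. This gives $\psi$.

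On a smooth model of $Y_w$, let $h$ be the pullback of the hyperplane class, and put $c_j=(\psi^*\theta)^jh^{n-1-j}$. Then $c_0=m$, and $c_1=nm|w|^2/\mu$ by Lemma 5.1. The Khovanskii–Teissier inequalities give
$$c_j\le m\,(n|w|^2/\mu)^j.$$

For $j\le r(w)$, the integral class $\psi_*(h^{n-1-j})$ is nonzero. It is monodromy invariant as $b$ varies. By Lemma 3.3, it is a positive integer multiple of the primitive class $\theta^{n-j}/(n-j)!$. So $c_j\ge n!/(n-j)!$, which gives (7). ∎

## 6. The possible root systems

**Proposition 6.1.** *One of the following holds.*

1. *$n=5$ and $\lambda$ is a root.*
2. *$R=A_\mu$ and $r(e_1)=1$. The image of $\psi:Y_{e_1}\dashrightarrow A_b$ is a smooth curve $C_b$ with Jacobian $A_b$, and the preimage of $P$ maps birationally onto $C_b$.*

*Proof.* By (5), $\lambda$ is a weight of norm $(n-1)/2$. Assume that it is not a root.

**Rank at most two.** Since $-\lambda\in W\lambda$, we have $\lambda=c\alpha$ for a root $\alpha$ and some $c\in\frac12\mathbf Z_{>0}$. If $c>1$, the section $s-\alpha$ contradicts (6). So $c=\frac12$, which gives $R=A_1$ and $n=2$. Case 2 holds, with $\psi$ given by the ruling and $C_b=\Theta_b$.

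For rank at least three there is no weight of norm $\frac12$, so from now on $n\ge3$.

**Type $A_\mu$, $\mu\ge3$.** For $w=e_1$ we have $m=\mu+1$ and $|w|^2/\mu=1/m$. Inequality (7) fails for $j=2$, so $r(e_1)=1$. The preimage of $P$ has degree $n$, so it maps birationally onto a curve of minimal class. Matsusaka's criterion [Ma] says that such a curve is smooth, with Jacobian $A_b$. This is case 2.

**Type $D_\mu$, $\mu\ge4$.** For $w=e_i$ we have $m=2\mu$ and $|w|^2=1$. Again (7) fails for $j=2$, so each $Q_{e_i}$ has rank one. Hence $f(w)=\det Q_w$ is homogeneous of degree $n-1$ and affine in each coordinate. Also $f(\lambda)\ne0$.

If the coordinates of $\lambda$ are integers, at least $n-1$ of them are nonzero. This contradicts $|\lambda|^2=(n-1)/2$.

Otherwise they all lie in $\frac12+\mathbf Z$, and we may take them to be positive. By (5), $\Theta\cdot(s-2e_i)=-2\lambda_i$ is negative and odd. By (6), $f(\lambda-2e_i)=0$, so $\partial_if(\lambda)=f(\lambda)/2$. Euler's identity gives
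$$n-1=\tfrac12\sum\lambda_i\le\sum\lambda_i^2=\tfrac12(n-1),$$
a contradiction.

**Type $E$.** As $|\lambda|^2\in\frac12\mathbf Z$, there are two possibilities. Either $\lambda\in\mathbf ZR$ and $n\equiv1\pmod 4$, or $R=E_7$, $\lambda\notin\mathbf ZR$ and $4\mid n$.

If $n=4$, then $\lambda$ is minuscule and there are $56>4!$ rulings, which is impossible. If $n=5$, then $\lambda$ is a root. So $n\ge8$, and $n\ge9$ for $E_8$. The following inequalities contradict (7) for the indicated $j$.

| $w$ | $m$ | $\lvert w\rvert^2/\mu$ | $j$ | Comparison |
|---|---|---|---|---|
| minuscule, $E_6$ | $27$ | $2/9$ | $3$ | $21/32>8/27$ |
| minuscule, $E_7$ | $56$ | $3/14$ | $3$ | $21/32>27/49$ |
| root, $E_8$ | $\le240$ | $1/4$ | $5$ | $560/2187>15/64$ |

So minuscule weights have $r\le2$. In $E_6$ and $E_7$, a root is a difference of two minuscule weights. Hence in all three types the roots have $r\le4$.

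A weight that is neither zero nor minuscule pairs to at least $2$ with some root. Subtracting that root lowers its norm by at least $2$. We can therefore write
$$\lambda=w+\alpha_1+\dots+\alpha_k,$$
where $w$ is zero or a minuscule weight of $E_7$, and each successive root raises the norm by at least $2$. Then
$$2|w|^2+4k\ \le\ n-1\ =\ r(\lambda)\ \le\ r(w)+4k.$$
For minuscule $w$ this would give $3\le2$. So $w=0$ and equality holds throughout. Hence $k\ge2$, every root has $r=4$, and $v=\alpha_1+\alpha_2$ has norm $4$ and $r(v)=8$.

In $E_6$ and $E_7$, a vector of norm $4$ is a difference of two minuscule weights. So $r(v)\le4$, a contradiction.

In $E_8$, choose standard coordinates with $v=2e_1$. For $i\ge2$ we have $Q_v=Q_{e_1+e_i}+Q_{e_1-e_i}$, and the ranks add. So all the forms $Q_u$ descend to the eight-dimensional space $N/\ker Q_v$. Use $Q_v$ to view them as endomorphisms of this space. Then $Q_{e_1\pm e_i}$ are complementary idempotents, so $J_i=2Q_{e_i}$ is an involution.

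Both $J_i+J_{i'}$ and $J_i-J_{i'}$ have four-dimensional kernel for $i\ne i'$. So $(J_iJ_{i'})^2=1$, and the $J_i$ commute. Diagonalizing them gives
$$Q_u=\operatorname{diag}\big((u,x_1),\dots,(u,x_8)\big),\qquad x_a\in\{\pm\tfrac12\}^8.$$

Count the pairs $(\alpha,a)$ with $\alpha$ a root and $(\alpha,x_a)\ne0$. Every root has rank $4$, so there are $960$ pairs. On the other hand, $x_a$ is non-orthogonal to $114$ roots if it is a root, and to $184$ roots otherwise. The equation $114t+184(8-t)=960$ has no integer solution. This is a contradiction. ∎

## 7. Identifying the variety

**Lemma 7.1.** *Let $(X',\Theta')$ be another algebraic Lagrangian family of principally polarized torsors over an open subset of $B$. Suppose that for general $b$ there is an isomorphism $(X_b,\Theta_b)\cong(X'_b,\Theta'_b)$ whose differential on $T_b^*B$ is a scalar. Then $X$ and $X'$ are birational over $B$.*

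*Proof.* These isomorphisms form a generically finite cover of $B$. On a dominant component, the scalar is a function $c$. For every local period $\eta$ of $X$, both $\eta$ and $c\eta$ are closed one-forms, so $dc\wedge\eta=0$. The periods span $T^*B$ and $n\ge2$, so $c$ is constant. An isomorphism of pairs is determined by its differential. Hence the component is birational to $B$. ∎

### 7.1. Case 2: a K3 surface

The surface is obtained by coisotropic reduction, an idea of Hurtubise used in [Sw].

Let $\mathrm{Gr}'$ be a smooth projective model of the cover of $\mathrm{Gr}$ associated with $e_1$. The form $\sigma_{e_1}$ is holomorphic on it, since on the Galois cover it is a linear combination of pullbacks of $\sigma$. It has rank two.

Write $Q_{e_1}=y^2$ with $y\in N^*$. This defines a hyperplane containing $\ell$, and hence a rational map $y:\mathrm{Gr}'\dashrightarrow B^\vee$. The kernel of $\sigma_{e_1}$ is $\operatorname{Hom}(\hat\ell,\ker y)$.

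On the lines through $b$, the point $y$ is the tangent direction of $C_b$ at $\psi(\ell)$. So there the map $y$ is $\psi$ followed by the canonical map
$$C_b\to\mathbf P(T_b^*B)=b^\perp\subset B^\vee.$$
In particular $dy$ vanishes on the directions in $\ker\sigma_{e_1}$ that fix $b$. As $b$ varies in $\ell$, these directions span $\ker\sigma_{e_1}$.

Thus the image of $y$ has dimension at most two. It meets a general hyperplane $b^\perp$ in a curve spanning that hyperplane, so it is a nondegenerate surface.

Let $\phi:S\to B^\vee$ be a smooth projective model of the Stein factorization of $y$, and put $H=\phi^*\mathcal O(1)$. The form $\sigma_{e_1}$ descends to $S$, so $K_S$ is effective. A general curve $D_b=\phi^{-1}(b^\perp)$ is therefore smooth and irreducible of genus at least two.

The general fibre of $\psi$ is irreducible, because the preimage of $P$ maps birationally to $C_b$. So the canonical map of $C_b$ factors through $D_b$. That map is an embedding or a double cover of a rational curve. Hence $C_b\cong D_b$.

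It follows that $H^2=2n-2$ and $K_S\cdot H=0$. Passing to the minimal model, we may assume that $S$ is a K3 or abelian surface. An abelian surface would have $h^0(H)=n-1$, whereas $h^0(H)\ge n+1$. So $S$ is a K3 surface and $B=|H|$.

Let $X'$ be the relative $\operatorname{Pic}^{n-1}$ of the smooth curves in $|H|$, with its theta divisor and Mukai's symplectic form. For $X'$ too, the canonical map $C_b\to\mathbf P(T_b^*B)$ is $\phi$. By Lemma 7.1, $X$ is birational to $X'$.

After tensoring by $H$, the variety $X'$ is an open subset of the moduli space with Mukai vector $(0,H,H^2)$. This is $\mathsf M(k,g)$, where $k$ is the divisibility of $H$. By (F1), $X$ is locally trivially deformation equivalent to $\widetilde{\mathsf M}(k,g)$.

### 7.2. Case 1: a cubic fourfold

Here $n=5$ and $\lambda\in\mathrm{MW}$. The section $z=s-\lambda$ has position zero, so it is monodromy invariant. As in §4.2, it comes from a rational section over $B$, which is regular outside codimension two. By (4), $z^*M=\mathcal O(-3)$.

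Let $k$ be the multiplicity of $\Theta_b$ at $z(b)$ for general $b$. The vertical tangent bundle along $z$ is $\Omega_B$. So the tangent cones define a nonzero section of $(\operatorname{Sym}^kT_B)(-3)$. By the Euler sequence, $k\ge3$.

Casalaina-Martin [CM] proved that an indecomposable principally polarized abelian fivefold with such a point is a hyperelliptic Jacobian or the intermediate Jacobian of a smooth cubic threefold. In the first case the Gauss map has degree $16$. By §4.1 and Proposition 4.2, this degree is $|R|$. No irreducible simply laced root system has $16$ roots.

So $X_b$ is an intermediate Jacobian. By Mumford's theorem [Be], $k=3$ and the projectivized tangent cone is the cubic threefold itself. Since
$$H^0\big(B,(\operatorname{Sym}^3T_B)(-3)\big)=H^0\big(B^\vee,\mathcal O(3)\big),$$
these threefolds are the hyperplane sections of a single cubic fourfold $Z\subset B^\vee$, possibly singular.

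Let $J(Z)$ be the family of intermediate Jacobians of the smooth hyperplane sections. It carries the Donagi–Markman Lagrangian structure [DM]. This structure is given by Griffiths residues on the hyperplane sections, so it extends from smooth cubics to $Z$ by continuity. Under the residue identification, the tangent cone of the theta divisor is again $Z\cap b^\perp$. By Lemma 7.1, $X$ is birational to $J(Z)$.

We finish with the degeneration argument of [Sa]. Choose a general smoothing $Z_t$ of $Z$. For general $t$, the variety $J(Z_t)$ has a compactification of type OG10 [LSV]. We obtain a projective degeneration of these manifolds with a central component birational to $X$. This component is not uniruled.

By [KLSV], such a degeneration has, after base change and birational modification, a smooth hyperkähler central fibre birational to that component. So $X$ is birational to a manifold of type OG10. By (F1), it is itself smooth of that type. This proves Theorem A. ∎

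### 7.3. Proof of Corollary B

As in [DHMV, Remark 2.3 and the proof of Theorem 3.1], deform $X$ so that it is projective, $\operatorname{Pic}X=\mathbf Zl+\mathbf Zm$, and $l$ is nef after a change of sign. We then use three recent results.

- A nef isotropic line bundle on a hyperkähler manifold is semiample [EM, OA1].
- The base of the resulting fibration is $\mathbf P^n$ [OA2].
- The pullback of $\mathcal O(1)$ is primitive [KOS, Remark 3.5].

So $l=c_1(\pi^*\mathcal O(1))$. One of $\pm m$ is relatively ample, and it is principal on the fibres. Theorem A applies, and the only smooth types in its list are $K3^{[n]}$ and OG10.

Both types have Fujiki constant $(2n-1)!!$ and a hyperbolic plane in their lattice, so any manifold with the same invariants has classes $l,m$ as required. The two types are distinguished by $b_2$. ∎
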